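# The fundamental lemma for Lie algebras in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the endoscopic fundamental lemma for Lie algebras over every non-archimedean local field, with no condition on the residue characteristic $p$. We extend it to the coadjoint representation and to tamely ramified groups. We also prove a non-standard fundamental lemma valid for every $p$: stable orbital integrals on the Lie algebra of a group equal those on the *dual* Lie algebra of the dual group.

## 1. Introduction

### Known results

Ngô [Ng] proved the fundamental lemma for Lie algebras (his Theorem 1) and its non-standard variant (his Theorem 2) for unramified groups in equal characteristic. The 2008 preprint assumes $p\nmid|W|$. The published version assumes that $p$ exceeds twice the Coxeter number. For large $p$, the results pass to characteristic zero [W2, CHL]. The second proof of Groechenig–Wyss–Ziegler [GWZ] and the weighted lemma of Halleck-Dubé [HD] also restrict $p$.

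The fundamental lemma for unramified *groups* is known for all $p$, by Hales [Ha] in characteristic zero and by Bartling–Ito [BI] in characteristic $p$. The usual passage to the Lie algebra needs an integral equivariant logarithm, which is unavailable at bad primes. To my knowledge, the Lie algebra statements were open at those primes.

### What is new

1. Ngô's Theorem 1 holds for **every local field and every $p$**, for both $\mathfrak g$ and $\mathfrak g^*$ (Theorem A).
2. It extends to **all tamely ramified quasi-split groups** and all their endoscopic data, again for every $p$ (Theorem A).
3. Ngô's Theorem 2 holds for every odd $p$ that is good for the isogeny, and it has a canonical form valid for **every $p$** (Theorem B). This form covers $B_n/C_n$ and $F_4$ at $p=2$, and $G_2$ at $p=3$.

We do not treat wildly ramified groups or weighted orbital integrals.

### Method and credit

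We use Ngô's theorems for large $p$, through Waldspurger's consequence that transfer commutes with the Fourier transform over all $p$-adic fields. The idea of applying this to functions supported on elements with regular reduction is due to Kazhdan and Varshavsky, who note that it recovers the fundamental lemma [KV, Remark 4.1.4]. They assume characteristic zero, $p\nmid |W|$, the existence of suitable regular elements over the residue field, and, for simplicity, that $G$ is unramified.

We make this argument work at all primes. We then remove the condition on the residue field by counting points over unramified extensions. Finally we reach characteristic $p$ by close local fields, a strategy used for groups by Henniart–Lemaire and in [BI].

## 2. Statements

### Groups and modules

Let $F$ be a non-archimedean local field with uniformizer $\varpi$ and residue field $k$ of order $q$. Let $F^s$ be a separable closure, $\mathcal O$ its valuation ring, $\Gamma_F$ the Galois group and $I$ the inertia group.

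A quasi-split group is given by a pinned split reductive $\mathbb Z$-group $G$ with a continuous action $\rho$ of $\Gamma_F$ by pinned automorphisms. We use the usual notation $B=TU$, $N$, $W$, $\Phi$, $x_\alpha$, $X_*=X_*(T)$, and write $\dot w$ for the Tits lift of $w\in W$. On $F^s$-points, $\sigma(\cdot)$ denotes the Galois action composed with $\rho(\sigma)$, and $G(F)$ is the group of fixed points. The group is *tame* if $p\nmid|\rho(I)|$ and *unramified* if $\rho(I)=1$.

A *standard module* is $V=\operatorname{Lie}G'$ or $V=(\operatorname{Lie}G')^*$, where $G'$ is a quasi-split group with the same pinned adjoint group as $G$. It is tame or unramified if $G'$ is. The main examples are $\mathfrak g$ and $\mathfrak g^*$. Decompose $V$ by weights:
$$V=A\oplus V_+\oplus V_-.$$
In the first case $A=X_*(T')$, and we put $(\lambda_\alpha,h_\alpha)=(\alpha,\alpha^\vee)$. In the second case $A=X^*(T')$, and we put $(\lambda_\alpha,h_\alpha)=(\alpha^\vee,\alpha)$. In both cases $\lambda_\alpha\in A^*$ and $h_\alpha\in A$ form a root datum, and
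$$x_\alpha(t)X=X\pm t\lambda_\alpha(X)v_\alpha\qquad (X\in A),\tag{1}$$
where $v_\alpha$ is a basis of the $\alpha$-weight space. A point $X$ of $A$ over a field is *regular* if $D(X)=\prod_{\alpha\in\Phi}\lambda_\alpha(X)\ne0$.

Put $K=G(F)\cap G(\mathcal O)$ and $L(V)=V(F)\cap V(\mathcal O)$. In the unramified case these are $G(O_F)$ and $V(O_F)$.

### Orbital integrals

Let $\sigma\mapsto w_\sigma\in W$ be a continuous cocycle. Put $\tau(\sigma)=w_\sigma\rho(\sigma)$, and let $T_\tau$ be the corresponding twist of $T$. A *regular pair* $(\tau,X)$ consists of such a $\tau$ and a regular $X\in A\otimes F^s$ with $w_\sigma\sigma(X)=X$. We record $\tau$ because in bad characteristic $X$ need not determine it.

Langlands and Shelstad [LS, §2] attach to the $a$-data $\lambda_\alpha(X)$ the cocycle
$$m_\sigma=\prod_{\alpha>0,\ w_\sigma^{-1}\alpha<0}\alpha^\vee(\lambda_\alpha(X))\cdot\dot w_\sigma\in N(F^s).$$
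For $z\in H^1(F,T_\tau)$ choose, if possible, $g\in G(F^s)$ with $g\sigma(g)^{-1}=z_\sigma m_\sigma$. Then $t\mapsto g^{-1}tg$ embeds $T_\tau$ in $G$ over $F$, and $g^{-1}X\in V(F)$. For $\kappa\in\operatorname{Hom}(X_*,\mathbb C^\times)$ fixed by $\tau$, put
$$J_G^\kappa(\tau,X;f)=|D(X)|^{1/2}\sum_z\langle z,\kappa\rangle\int_{g^{-1}T_\tau(F)g\backslash G(F)}f(x^{-1}g^{-1}X)\,\frac{dx}{dt}.$$
The pairing is that of Tate–Nakayama, and classes $z$ with no $g$ are omitted. We give volume one to $K$ and to $T_\tau(F)^0$, the group of integral points of the connected Néron model.

This is the usual normalized $\kappa$-orbital integral with the Langlands–Shelstad transfer factor, up to the convention $\kappa\leftrightarrow\kappa^{-1}$. For $\kappa=1$ it is the stable orbital integral.

*Comparison with Ngô's base point.* Kottwitz [K1] showed that $z=1$ on Kostant's section. The verification works whenever that section is available. Let $e_-$ be the sum of the negative simple root vectors, and let $y_X\in U^-$ satisfy $y_XX=X+e_-$. For simple $\alpha$, the element $x_\alpha(-\alpha(X))$ carries $X+e_-$ to $s_\alpha X+e_-$. A computation in $\mathrm{SL}_2$ gives
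$$y_{s_\alpha X}^{-1}\,x_\alpha(-\alpha(X))\,y_X=\alpha^\vee(\alpha(s_\alpha X))\,\dot s_\alpha .$$
Write the Kostant point as $y^{-1}(X+e_-)$ with $y\in U$, and put $g=y_X^{-1}y$. Multiplying along a reduced word for $w_\sigma$ gives $g\sigma(g)^{-1}=m_\sigma$.

### The theorems

An *endoscopic datum* consists of $\kappa\in\operatorname{Hom}(X_*,\mathbb C^\times)$ and a continuous action $\rho_H$ with $\rho_H(\sigma)\in W\rho(\sigma)$. The action must fix $\kappa$ and preserve a positive system $\Phi_H^+$ of $\Phi_H=\{\alpha:\kappa(\alpha^\vee)=1\}$.

Replacing $(\Phi,\rho)$ by $(\Phi_H,\rho_H)$ in the root data of $G$ and $G'$ defines a quasi-split group $H$ and a standard module $V_H$, with the same $T$ and $A$. A regular pair for $H$ is *$G$-regular* if it is also a regular pair for $G$. Consider the condition
$$\rho_H(I)\text{ preserves some positive system of }\Phi.\tag{$*$}$$
For unramified $G$, it says that $H$ is unramified.

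**Theorem A.** *Let $F$ be any non-archimedean local field, $G$ a tame quasi-split group, and $V$ a tame standard module. For every endoscopic datum and every $G$-regular pair,*
$$J^\kappa_G(\tau,X;1_{L(V)})=\begin{cases}J^1_H(\tau,X;1_{L(V_H)})&\text{if }(*)\text{ holds},\\0&\text{otherwise}.\end{cases}$$

For unramified $G,H$ and $V=\mathfrak g$, this is Ngô's Theorem 1 with the hypothesis on $p$ deleted.

**Theorem B.** *Let $F$ be any non-archimedean local field. Let $G_1,G_2$ be unramified groups with unramified standard modules $V_1,V_2$. Suppose given an equivariant isomorphism $\iota:A_1\otimes\mathbb Z_{(p)}\to A_2\otimes\mathbb Z_{(p)}$, a bijection $\alpha\mapsto\alpha'$ of simple roots, and $c_\alpha\in\mathbb Z_{(p)}^\times$ such that*
$$\iota(h_\alpha)=c_\alpha h_{\alpha'},\qquad\lambda_{\alpha'}\circ\iota=c_\alpha\lambda_\alpha .$$
*Identify the Weyl groups by $\iota$. Then for every regular pair,*
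$$J^1_{G_1}(\tau,X;1_{L(V_1)})=J^1_{G_2}(\tau,\iota X;1_{L(V_2)}).$$

Let $G^\vee$ be the unramified group with root datum dual to that of $G$. The hypothesis holds for **every** $p$ with $V_1=\operatorname{Lie}G$, $V_2=(\operatorname{Lie}G^\vee)^*$ and $\iota=\mathrm{id}$.

For $V_i=\operatorname{Lie}G_i$ we obtain Ngô's Theorem 2; the measures agree with his by (2) below. If $p$ is odd, the $c_\alpha$ are automatically units, because $\lambda_\alpha(h_\alpha)=2$.

At $p=2$ the unit condition cannot be dropped. Take $\mathfrak{sl}_2$ and $\mathfrak{pgl}_2$ over $\mathbb Q_2$, with $A_1=A_2=\mathbb Z$ and $X=\sqrt2$. The left side is nonzero. The right side is zero, since $\operatorname{tr}^2-4\det=2$ has no solution in $\mathfrak{gl}_2(\mathbb Z_2)$.

We prove the two theorems together. In Theorem B we write $(G,V,\kappa)$ for $(G_1,V_1,1)$ and $(H,V_H)$ for $(G_2,V_2)$, suppress $\iota$, and regard $(*)$ as true. In both settings, the dual modules $V^*,V_H^*$ satisfy the same hypotheses as $V,V_H$.

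## 3. The analytic input

Say that $f$ and $f_H$ *match* if $J^\kappa_G(\tau,X;f)=J^1_H(\tau,X;f_H)$ for all $G$-regular pairs. Fix an additive character $\psi$ of $F$ that is trivial on $\varpi O_F$ but not on $O_F$. For $f\in C_c^\infty(V^*(F))$ put $\hat f(X)=\int f(Y)\psi(\langle X,Y\rangle)\,dY$.

**Theorem W** (Waldspurger, using [Ng]). *Let $\operatorname{char}F=0$, with $p$ arbitrary. There is a constant $c\neq0$ such that whenever $f$ matches $f_H$, the function $\hat f$ matches $c\hat f_H$.*

For ordinary endoscopy, see [W1] and [KV, §4.1]. For non-standard endoscopy, see [W3, §1.8]. Both are recalled in [W4, §4.10]. These sources use Lie algebras, with invariant forms that agree on Cartan subalgebras. The following remarks translate them to our setting.

*Modules.* Over $\mathbb Q$, both $V$ and $V^*$ are the sum of $\mathfrak g_{\rm der}$ and a trivial $G$-module, compatibly with the corresponding decompositions for $H$. Matching is checked separately over each point of the trivial summand, and the Fourier transform is a tensor product. So trivial summands may be added or removed.

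*Transfer factors.* Under such an identification, $\lambda_\alpha=r_\alpha\alpha$ with $r_\alpha\in\mathbb Q^\times$ invariant under $W$ and $\Gamma_F$. Then $m$ is the cocycle for the $a$-data $\alpha(X)$ and the pinning rescaled by the $r_\alpha$. Changing the pinning multiplies the transfer factor by a constant [LS, §3.2].

*Measures in Theorem B.* Let $|\omega|$ be the measure on $T_\tau(F)$ given by the product of the $d\log$'s of a basis of characters. By [GG, CY],
$$\operatorname{vol}_{|\omega|}T_\tau(F)^0=q^{-a/2}L(1)^{-1},\tag{2}$$
where $a$ and $L(s)$ are the Artin conductor and $L$-factor of $X_*(T_\tau)\otimes\mathbb Q$. This volume is multiplicative and invariant under isogeny. So our measures correspond under the isomorphism of Cartan subalgebras, up to a constant independent of $\tau$. Moreover, a stable orbital integral is an integral over $(T_\tau\backslash G)(F)$. Passing to simply connected covers, as in [W3], therefore changes it only by a constant.

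## 4. Preliminaries

Let $E/F$ be a finite Galois extension with group $\Gamma$, uniformizer $\pi$ and normalized valuation $v$.

**Lemma 1.**

(a) *Over any field, if $s\in A$ is regular, then $y\mapsto ys$ is an isomorphism $U\to s+V_+$. If $gs\in A$, then $g\in N$.*

(b) *Let $X\in A\otimes E$ be regular, and let $y\in U(E)$ satisfy $y^{-1}X\in V(O_E)$. Then $X$ is integral and*
$$y\in U_b:=\delta^{-1}U(O_E)\delta,\qquad\text{where } b=\max_\alpha v(\lambda_\alpha(X)),\quad\delta=\prod_{\alpha>0}\alpha^\vee(\pi^b).$$

*Proof.* By (1), the $v_\alpha$-coordinate of $\prod_\beta x_\beta(t_\beta)\cdot X$ is $\pm\lambda_\alpha(X)t_\alpha$ plus a sum of monomials $t_{\beta_1}\cdots t_{\beta_j}$ with $j\ge2$ and $\sum\beta_i=\alpha$. Their coefficients are integral linear forms in $X$. This triangular system gives the isomorphism in (a), also in families.

For (b), apply it to $y^{-1}$. The $A$-component of $y^{-1}X$ is $X$, so $X$ is integral. Induction on the height gives $v(t_\alpha)\ge-b(2\operatorname{ht}\alpha-1)$, whence $y\in U_b$.

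Finally, suppose $gs=s'\in A$. Write $g=yy'n$ with $y\in U$, $y'\in U^-$, $n\in N$. Then $y^{-1}s'=y'ns$ lies in $(s'+V_+)\cap(ns+V_-)$. Hence $s'=ns$ and $y=y'=1$. ∎

Choose $a_0\in O_E$ with nonzero trace. Put $d=v(\operatorname{Tr}a_0)$ and $a=a_0/\operatorname{Tr}a_0$. If $E/F$ is tame, we can take $d=0$.

**Lemma 2.** *Let $\mathcal G$ be a smooth affine $\mathbb Z$-group with $\Gamma$-action, and let $\mathcal G_r\subset\mathcal G(O_E)$ be the congruence subgroup of level $\pi^r$. If $r>2d$, every 1-cocycle of $\Gamma$ in $\mathcal G_r$ is a coboundary in $\mathcal G_{r-d}$. For commutative $\mathcal G$, the same holds in every positive degree.*

*Proof.* Reduce the cocycle to $c_\sigma\in\operatorname{Lie}\mathcal G\otimes\pi^rO_E/\pi^{2r}O_E$. The element $x=\sum_\sigma\sigma(a)c_\sigma$ has level at least $r-d$, and $c_\sigma\equiv x-\sigma(x)$ modulo $\pi^{2r-d}$. Correcting by a lift of $x$ gives a cocycle of level $2r-2d>r$. Iterate and pass to the limit. In higher degree, use the same contracting homotopy defined by $a$. ∎

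### The special fibre

Let $\Theta$ be the image of $I$ acting on $G$ and $G'$. It is cyclic of order prime to $p$. Put
$$\bar G=(G_{\bar k}^\Theta)^\circ,\qquad\bar V=V(\bar k)^\Theta=\bar A\oplus\bar V_+\oplus\bar V_-.$$
These are defined over $k$; write $\mathrm{Fr}$ for Frobenius. In the unramified case they are just the reductions of $G$ and $V$. We use the following standard facts on pinned automorphisms [St].

- The group $G_{{\rm sc},\bar k}^\Theta$ is connected.
- The group $\bar G$ is reductive, with maximal torus $\bar T=T\cap\bar G$, Borel subgroup $\bar B=\bar TU^\Theta$ and Weyl group $W^\Theta$.
- The nonzero weights of $\bar V$ are the roots of $\bar G$, each with multiplicity one.

Let $L^+(V)$ be the kernel of reduction on $L(V)$. Decomposing $V$ into $\Theta$-eigenspaces over an unramified extension gives
$$L(V)/L^+(V)=\bar V(k),\qquad L(V)=L^+(V^*)^\perp,\tag{3}$$
where $\perp$ refers to $\psi(\langle\cdot,\cdot\rangle)$.

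Call $V$ *rich* if both $\bar A$ and $\bar A^*$ contain regular elements.

**Lemma 3.** *It suffices to prove Theorems A and B for rich $V$.*

*Proof.* Let $Q$ be the span of the $h_\alpha$, and let $P$ be the dual of the span of the $\lambda_\alpha$. The root datum amounts to a factorization $Q\xrightarrow{i}A\xrightarrow{j}P$ of the canonical map. Define two more root data:

- $A'=A\oplus P$, with $i'=(i,0)$ and $j'=j+\mathrm{id}$;
- $A''=A'\oplus Q$, with $i''=(i',\mathrm{id})$ and $j''=j'\circ\mathrm{pr}_1$.

The maps $A\hookrightarrow A'\twoheadleftarrow A''$ are homomorphisms of root data. By [Ja, II.1.14], they give maps of tame standard modules $V\hookrightarrow V'\twoheadleftarrow V''$ that are bijective on nonzero weight spaces. The same holds for $H$. In Theorem B, $\iota$ extends to the new lattices because the $c_\alpha$ are units.

Since $L(V)=L(V')\cap V(F)$, the theorem for $V'$ implies it for $V$. The kernel $Z$ of $V''\to V'$ is a trivial $G$-module, and it is the same for $H$. By tameness, $L(V'')\to L(V')$ is onto. So integration along $Z(F)$, with $Z(F)\cap L(V'')$ of volume one, sends $1_{L(V'')}$ to $1_{L(V')}$. It commutes with orbital integrals. Thus the theorem for $V''$ implies it for $V'$.

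It remains to show that $V''$ is rich. By construction, the spans of the $\lambda_\alpha$ and of the $h_\alpha$ are now direct summands. Every root is $W^\Theta$-conjugate to a positive root $\alpha$ in the span of a single $\Theta$-orbit $S$ of simple roots. The diagram of $S$ is a union of $A_1$'s or of $A_2$'s. In either case, the sum of the $\Theta$-orbit of $\lambda_\alpha$ is the primitive vector $\sum_{\beta\in S}\lambda_\beta$. This invariant form is nonzero modulo $p$, hence nonzero on $\bar A''$. There it is a multiple of $\lambda_\alpha$, so $\lambda_\alpha\ne0$ on $\bar A''$. The same argument applies to $h_\alpha$. ∎

From now on $V$ is rich.

If $Y\in V$ is conjugate to an element of $s+V_+$ with $s\in A$, the Bruhat decomposition shows that the orbit $Ws$ depends only on $Y$. Call this orbit $\chi(Y)$. It is defined for every $Y$ over an algebraically closed field of characteristic zero.

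It is also defined for every $Y\in\bar V$. Indeed, $\bar G\times^{\bar B}(\bar A+\bar V_+)\to\bar V$ is a proper map between irreducible varieties of the same dimension. It has finite fibres over regular elements by Lemma 1, so it is onto. If $\chi(Y)$ is regular, Lemma 1 further shows that $Y$ is $\bar G$-conjugate into $\bar A$.

## 5. A finite Fourier transform

Call a function $\varphi$ on $A^*\otimes\bar k$ *balanced* if it is $W$-invariant, is supported on regular elements, and satisfies
$$\sum_{s\in\bar A^*,\ w\mathrm{Fr}(s)=s}\varphi(s)=1\qquad\text{for all }w\in W^\Theta.$$

**Lemma 4.** *If $q\ge|\Phi|+2|W|$, a balanced function exists.*

*Proof.* Let $R$ be the set of regular $s\in\bar A^*$ with the following two properties for each $w\in W$:

- if $ws\in\bar A^*$, then $w$ stabilizes $\bar A^*$;
- if $ws=s$, then $w$ fixes $\bar A^*$ pointwise.

Then $R$ is the complement of at most $|\Phi|+2|W|$ proper subspaces.

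Let $\Omega$ be the group of automorphisms of $\bar A^*$ induced by its stabilizer in $W$. It acts freely on $R$. The finite sets $R_\omega=\{s\in R:\omega\mathrm{Fr}(s)=s\}$, for $\omega\in\Omega$, are therefore disjoint, and they are permuted by $\Omega$. They are nonempty, because a $k$-vector space is not a union of $q$ proper subspaces. Put $\varphi=1/|R_\omega|$ on $WR_\omega$, and $\varphi=0$ off these sets. ∎

**Lemma 5.** *Let $\varphi$ be balanced, and let $X\in\bar V(k)$ satisfy $\chi(X)=0$. Then*
$$\sum_{Y\in\bar V^*(k)}\varphi(\chi(Y))\,\psi(\langle X,Y\rangle)=\begin{cases}q^{\dim\bar V-\dim\bar A}&X=0,\\0&X\ne0.\end{cases}$$

*Proof.* We follow Springer's construction [Sp], in the form given by Lusztig and Brylinski, checking that it needs no hypothesis on $p$. Put
$$\Sigma=\{(g\bar B,Y):g^{-1}Y\in\bar A^*+\bar V^*_+\}.$$
This variety is smooth of dimension $\dim\bar V$. Let $\pi_1:\Sigma\to\bar V^*$ and $\pi_2:\Sigma\to\bar A^*$ be the natural maps.

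By Lemma 1, the regular part of $\Sigma$ is $\bar G/\bar T\times\bar A^*_{\rm reg}$. The group $W^\Theta$ acts freely on it by $w(g\bar T,s)=(g\dot w^{-1}\bar T,ws)$, and the orbits are the fibres of $\pi_1$. This holds even if $W^\Theta$ does not act faithfully on $\bar A^*$.

The variety $\Sigma\times_{\bar V^*}\Sigma$ is a union of vector bundles over the $\bar G$-orbits in $(\bar G/\bar B)^2$. Each is irreducible of dimension $\dim\Sigma$ and meets the regular part. So the nonregular part has smaller dimension, and the proper maps $\pi_1$ and $(\pi_1,\pi_2)$ are small.

Their direct images of $\bar{\mathbb Q}_\ell$ are therefore shifted intermediate extensions from the regular part. Hence $R(\pi_1,\pi_2)_*\bar{\mathbb Q}_\ell$ is equivariant for the action of $W^\Theta$ on $\bar A^*$, compatibly with Frobenius, and
$$(R\pi_{1*}\bar{\mathbb Q}_\ell)^{W^\Theta}=\bar{\mathbb Q}_\ell.\tag{4}$$

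Consider the equivariant complex $\mathcal C=R\pi_{2!}\mathcal L_\psi(\langle X,Y\rangle)$, where $\mathcal L_\psi$ is the Artin–Schreier sheaf. Integrate first along the affine fibres of $\Sigma\to\bar G/\bar B\times\bar A^*$. The result vanishes unless $g^{-1}X\in\bar A+\bar V_+$. In that case $g^{-1}X\in\bar V_+$, because $\chi(X)=0$, and so $\langle X,Y\rangle$ vanishes on the fibre. Thus the cohomology sheaves of $\mathcal C$ are constant.

Let $\mathcal H$ be the alternating sum of their spaces of global sections. For regular $s$ fixed by $w\mathrm{Fr}$, the trace formula gives
$$\sum_{g\bar T\,:\,(g\bar T,s)\text{ fixed by }w\mathrm{Fr}}\psi(\langle X,gs\rangle)=\operatorname{tr}(w\mathrm{Fr},\mathcal H).$$
Each regular $Y\in\bar V^*(k)$ has $|W^\Theta|$ preimages, and each preimage is fixed by exactly one $w\mathrm{Fr}$. Since $\varphi$ is balanced, the sum in the lemma equals
$$|W^\Theta|^{-1}\sum_w\operatorname{tr}(w\mathrm{Fr},\mathcal H)=\operatorname{tr}(\mathrm{Fr},\mathcal H^{W^\Theta}).$$

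The group $W^\Theta$ acts trivially on the compactly supported cohomology of the vector space $\bar A^*$. So (4) gives
$$q^{\dim\bar A}\operatorname{tr}(\mathrm{Fr},\mathcal H^{W^\Theta})=\operatorname{tr}\big(\mathrm{Fr},R\Gamma_c(\bar A^*,\mathcal C)^{W^\Theta}\big)=\sum_{Y\in\bar V^*(k)}\psi(\langle X,Y\rangle).$$
The last sum is $q^{\dim\bar V}$ for $X=0$, and zero otherwise. ∎

## 6. Characteristic zero and large residue field

In this section $\operatorname{char}F=0$. Conjugating $(\tau,X,\kappa)$ by $W$ does not change $J_G^\kappa$, because the splitting invariant does not depend on the Borel subgroup [LS, §2.3].

**Lemma 6.** *Let $(\tau,X)$ be a regular pair with $X$ integral and all $\lambda_\alpha(X)$ units. If $\tau(I)$ preserves a positive system of $\Phi$, then*
$$J_G^\kappa(\tau,X;1_{L(V)})=\operatorname{vol}\big(T_\tau(F)\cap T(\mathcal O)\big)^{-1}.$$
*Otherwise the integral is zero.*

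*Proof.* Call $g\in G(F^s)$ *contributing* if $g^{-1}X$ is integral and $g\sigma(g)^{-1}=z_\sigma m_\sigma$ for some cocycle $z$ in $T$. The integrals are supported on such $g$.

We may multiply $g$ on the left by $T(F^s)$, which changes $z$ by a coboundary. By Hilbert 90, we can thus arrange $g\in G(E)$ for a common splitting field $E$ of the data. By the Iwasawa decomposition and Lemma 1(b) with $b=0$, we can further arrange $g\in G(O_E)$.

The reduction $\bar g^{-1}\bar X$ lies in $\bar V$ and is regular, so it is $\bar G$-conjugate into $\bar A$. By Lemma 1(a),
$$\bar g=nh,\qquad n\in N(\bar k),\quad h\in\bar G(\bar k).$$
Let $w$ be the class of $n$ in $W$. For $\sigma\in I$, reducing $g\sigma(g)^{-1}$ gives $\tau(\sigma)=w\rho(\sigma)w^{-1}$. Hence $\tau(I)$ preserves $w\Phi^+$. This proves the vanishing statement.

Now suppose $\tau(I)$ preserves a positive system. After conjugating, we have $w_\sigma=1$ for $\sigma\in I$. All fields may then be taken tame. By Lemma 2 with $d=0$, an integral cocycle whose reduction is a coboundary is itself an integral coboundary.

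The cocycle $m$ is integral, is trivial on $I$, and comes from $G_{\rm sc}$. Its reduction is a coboundary, by Lang's theorem for the connected group $G^\Theta_{{\rm sc},\bar k}$. So $m_\sigma=g_0\sigma(g_0)^{-1}$ for some $g_0\in G(\mathcal O)$. This $g_0$ contributes, with $z=1$.

Let $g$ be any contributing element, normalized as above. Now $w\in W^\Theta$, so $w$ is represented in $\bar G$, and we can take $n\in T(\bar k)$. The reduction of $z$ is then cohomologous to $h\sigma(h)^{-1}\bar m_\sigma^{-1}$. This cocycle is trivial on $I$ and has values in the connected torus $\bar T$. By Lang's theorem and Lemma 2, $z$ is a coboundary in $T(\mathcal O)$. Hence $g\in T(\mathcal O)g_0K$.

Thus only $z=1$ occurs, and its integrand is the characteristic function of $g_0^{-1}T_\tau(F)g_0K$. ∎

**Proposition 7.** *Theorems A and B hold if $\operatorname{char}F=0$ and $q\ge|\Phi|+2|W|$.*

*Proof.* We first compare the conditions of Lemma 6 for $G$ and for $H$. In Theorem B, both say that $\tau$ is unramified, and both volumes are one.

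In Theorem A the two tori are equal. The group $\tau(I)$ preserves a positive system of $\Phi_H$ exactly when $\tau|_I$ is $W_H$-conjugate to $\rho_H|_I$. Also, a positive system of $\Phi$ induces one of $\Phi_H$. So the condition for $G$ holds exactly when both $(*)$ and the condition for $H$ hold.

Assume $(*)$. After conjugating the datum by $W$, we have $\rho_H|_I=\rho|_I$. Then $V_H$ is tame and rich, with the same $\bar A$. Its Frobenius on $\bar A$ differs from that of $V$ by an element of $W^\Theta$. So a balanced function $\varphi$ for $G$, which exists by Lemma 4, is also balanced for $H$.

Let $f$ equal $\varphi(\chi(\bar Y))$ for $Y\in L(V^*)$, and zero elsewhere. Define $f_H$ in the same way. By the Iwasawa decomposition, an integral $Y$ is $G(\mathcal O)$-conjugate into $A^*+V^*_+$. So $\chi(Y)$ is integral and reduces to $\chi(\bar Y)$. Lemma 6 now shows that $f$ and $f_H$ match.

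By Theorem W, $\hat f$ matches $c\hat f_H$. Multiply both functions by the characteristic function of the set where $\chi$ is integral with zero reduction. This preserves matching. By (3) and Lemma 5, the resulting functions are nonzero multiples of $1_{L^+(V)}$ and $1_{L^+(V_H)}$.

The same argument with $V$ and $V^*$ exchanged shows that $1_{L^+(V^*)}$ matches a multiple of $1_{L^+(V_H^*)}$. Applying Theorem W and (3) again, we find that
$$1_{L(V)}\text{ matches }c'\,1_{L(V_H)}$$
for some constant $c'$.

Take $\tau=\rho_H$. By Lemma 4 applied to $V^*$, there is a $G$-regular element of $\bar A$ fixed by the Frobenius of $H$. By tameness it lifts to a pair $(\tau,X)$. Lemma 6 at this pair gives $c'=1$.

If $(*)$ fails, $f$ matches $0$ by Lemma 6. The same steps show that $1_{L(V)}$ matches $0$. ∎

This proposition places no condition on $p$.

## 7. A finite formula for orbital integrals

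Let $F$ be arbitrary, and fix a $G$-regular pair $(\tau,X)$. We may assume that $X$ is integral, since otherwise both sides vanish by Lemma 1(b). Choose a finite Galois extension $E/F$, with group $\Gamma$, through which all the actions factor. Keep the notation $\pi,v,d,b,\delta$ of §4. Let $e$ be the ramification index and $q_E$ the order of the residue field of $E$. In this section $\Gamma$ acts on $X_*$ through $\tau$.

Let $u$ be a 2-cocycle whose class generates $H^2(\Gamma,E^\times)$. Let $\nu$ run through representatives of $\hat H^{-1}(\Gamma,X_*)$. By Tate–Nakayama, the cup products
$$z^\nu_\sigma=\prod_{\gamma\in\Gamma}(\tau(\sigma\gamma)\nu)(u_{\sigma,\gamma})$$
represent $H^1(F,T_\tau)$. If $u$ is the fundamental class, then $\langle z^\nu,\kappa\rangle=\kappa(\nu)$.

Put $c^\nu=z^\nu m$ and
$$S_\nu=\{g\in G(E):g\sigma(g)^{-1}=c^\nu_\sigma\text{ for all }\sigma,\ \ g^{-1}X\in V(O_E)\}/K.$$
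The discrete torsion-free group $\Lambda=\{\mu(\varpi):\mu\in X_*^\Gamma\}$ acts freely on $S_\nu$. The Kottwitz homomorphism [K2, §7] identifies $T_\tau(F)/T_\tau(F)^0$ with $(X_{*,I})^\Gamma$. Therefore
$$J^\kappa_G(\tau,X;1_{L(V)})=\frac{|D(X)|^{1/2}}{[(X_{*,I})^\Gamma:X_*^\Gamma]}\sum_\nu\langle z^\nu,\kappa\rangle\,|\Lambda\backslash S_\nu|.\tag{5}$$

We separate what this formula depends on into two kinds.

- The *discrete data* are the root data with their $\Gamma$-actions, the inertia subgroup of $\Gamma$, the integer $d$, and the valuations of the $\lambda_\alpha(X)$ and the $u_{\sigma,\gamma}$.
- The *parameters* are $\pi$, the coordinates of $X$, and the unit parts relative to $\pi$ of $\sigma(\pi)$, $\lambda_\alpha(X)$ and $u_{\sigma,\gamma}$, together with the inverses of these units.

**Lemma 8.** *Put $r=2d+1$. There are integers $n\ge r$ and $l$, and a finite set $M\subset X_*$, depending only on the discrete data, such that*
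$$|\Lambda\backslash S_\nu|=\frac{q_E^{\,l}}{|G(O_E/\pi^r)^\Gamma|}\sum_{\mu\in M}|Y_{\mu,\nu}|.\tag{6}$$
*Here $Y_{\mu,\nu}\subset U(O_E/\pi^n)\times G(O_E/\pi^r)$ is defined by congruences modulo powers of $\pi$ dividing $\pi^n$. These congruences are polynomial in the coordinates, their $\Gamma$-conjugates and the parameters. The polynomials have integer coefficients and depend only on the discrete data.*

*Proof.* For $g\in G(E)$ put $a_\sigma=g^{-1}c^\nu_\sigma\sigma(g)$. The set $S_\nu$ injects into $G(E)/G(O_E)$. Its image consists of the cosets for which $g^{-1}X$ is integral and $a_\sigma$ is a coboundary in $G(O_E)$. By Lemma 2, this is equivalent to the following conditions:

1. $g^{-1}X\in V(O_E)$;
2. $a_\sigma\in G(O_E)$ for all $\sigma$;
3. there is $h\in G(O_E/\pi^r)$ with $a_\sigma\equiv h\sigma(h)^{-1}\pmod{\pi^r}$ for all $\sigma$.

When $h$ exists, there are exactly $|G(O_E/\pi^r)^\Gamma|$ choices for it.

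By the Iwasawa decomposition and Lemma 1(b), each such coset has a representative
$$g=\mu(\pi)\,\delta^{-1}y\delta,\qquad\mu\in X_*,\quad y\in U(O_E).$$
Here $\mu$ is unique, and $y$ is unique modulo $\delta U(O_E)\delta^{-1}$. This subgroup has index $q_E^{l_0}$, where $l_0=2b\sum_{\alpha>0}\operatorname{ht}\alpha$.

Fix a closed embedding of $G$ in a special linear group over $\mathbb Z$. Condition 2 gives
$$\mu(\pi)^{-1}c^\nu_\sigma\,\sigma(\mu(\pi))\in U_b\,G(O_E)\,U_b.$$
Comparing valuations of matrix entries bounds $\tau(\sigma)\mu-\mu$ in terms of the discrete data. So $\mu$ lies in a finite set of cosets of $eX_*^\Gamma$ determined by those data. Let $M$ be a set of representatives for these cosets. The group $\Lambda$ translates $\mu$ simply transitively on each coset. Hence $|\Lambda\backslash S_\nu|$ is the number of points of $S_\nu$ with $\mu\in M$.

For $\mu\in M$, the entries of $g^{-1}X$ and of $a_\sigma$ become polynomials of the stated kind after multiplication by a fixed power $\pi^{n_0}$. Take $n\ge n_0+r$. Let $Y_{\mu,\nu}$ be the set of pairs $(y\bmod\pi^n,h)$ satisfying conditions 1–3. Counting gives (6), with $l=l_0-n|\Phi^+|$. ∎

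Formulas (5) and (6) apply equally to $H$, with $\kappa=1$.

## 8. End of the proofs

### Characteristic zero, any residue field

Take $u$ to be the fundamental class. For $j\equiv1\pmod{|\Gamma|}$, let $F_j/F$ be unramified of degree $j$. Then $E_j=E\otimes_FF_j$ is a Galois field extension of $F_j$ with group $\Gamma$. The discrete data and the parameters are unchanged. The invariant of $u$ is multiplied by $j$, so $u$ is still the fundamental class.

By Greenberg's construction,
$$O_{E_j}/\pi^n=(O_E/\pi^n)\otimes_{W(k)}W(\mathbb F_{q^j})$$
is the ring of $\mathbb F_{q^j}$-points of a ring scheme over $k$ with $\Gamma$-action, independent of $j$. Here $W(\cdot)$ denotes Witt vectors. So $Y_{\mu,\nu}$ and $G(O_{E_j}/\pi^r)^\Gamma$ are the sets of $\mathbb F_{q^j}$-points of fixed $k$-schemes of finite type. By rationality of zeta functions, their cardinalities are finite sums $\sum\pm\beta^j$ with $\beta\in\mathbb C^\times$. The factors $|D(X)|_{F_j}^{1/2}$ and $q_{E_j}^l$ are also $j$-th powers of constants.

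Substitute (5) and (6) into the difference of the two sides of the theorem over $F_j$, and clear the nonzero denominators. The result has the form
$$\sum_i C_i\beta_i^{\,j},\qquad\beta_i\in\mathbb C^\times .$$
By Proposition 7, it vanishes at $j=1+t|\Gamma|$ for all large $t$. Group the terms according to the value of $\beta_i^{|\Gamma|}$. A Vandermonde determinant then shows that it vanishes for all $t\ge0$. The case $t=0$ is the theorem for $F$.

### Positive characteristic

Let $\operatorname{char}F=p$, and again take $u$ to be the fundamental class. We use Deligne's theorem on close local fields [De] in the following form. For every $n'$ there is a Galois extension $E'/F'$ of local fields of characteristic zero, with group $\Gamma$, and a $\Gamma$-equivariant ring isomorphism
$$O_E/\pi^{n'}\cong O_{E'}/\pi'^{\,n'},\qquad\pi\mapsto\pi'.$$
Take $n'$ large compared with $n$, $d$ and $b$. The residue fields and inertia groups agree, and a lift of $a_0$ gives an element $a'$ of trace one with the same $d$. Writing $\mathcal U^i$ for the higher unit groups, we also get an equivariant isomorphism
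$$E^\times/\mathcal U^{n'-1}\cong E'^\times/\mathcal U^{n'-1}.$$
The same root data and $\Gamma$-actions define groups and modules over $F'$, satisfying the same hypotheses. It remains to transfer $X$, $u$ and $\kappa$.

*The element $X$.* Lift $X\bmod\pi^{n'}$ to $\tilde X\in A\otimes O_{E'}$, and put
$$X'=\sum_{\sigma\in\Gamma}w_\sigma\sigma(a'\tilde X).$$
This element is fixed by the twisted action and is congruent to $\tilde X$ modulo $\pi'^{\,n'-d}$. So $(\tau,X')$ is a $G$-regular pair, with the same valuations $v(\lambda_\alpha)$ as $X$.

*The cocycle $u$.* Lift $u$ to a cochain in $E'^\times$. Its coboundary is a 3-cocycle in $\mathcal U^{n'-1}$. By Lemma 2, we can correct the lift to a cocycle $u'$ that agrees with $u$ modulo $\mathcal U^{n'-1-d}$.

If a power of $u'$ is a coboundary, then the same power of $u$ is cohomologous to a cocycle in $\mathcal U^{n'-1-d}$, and so is trivial by Lemma 2. Therefore the class of $u'$ has order $|\Gamma|$. It is $j$ times the fundamental class, for some $j$ prime to $|\Gamma|$.

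*The element $\kappa$.* Each $\kappa(\nu)$ is a $|\Gamma|$-th root of unity. Choose an automorphism $\eta$ of $\mathbb C$ with $\eta(\zeta)^j=\zeta$ for all such roots $\zeta$, and put $\kappa'=\eta\circ\kappa$. Then $(\kappa',\rho_H)$ is an endoscopic datum with the same $\Phi_H$, and
$$\langle z'^{\,\nu},\kappa'\rangle=\kappa'(\nu)^j=\kappa(\nu)=\langle z^\nu,\kappa\rangle.$$

The two situations now have the same discrete data and the same parameters modulo $\pi^n$. By (5) and (6), each side of the theorem for $(F,X,\kappa)$ equals the corresponding side for $(F',X',\kappa')$. The theorem holds over $F'$, so it holds over $F$.

Together with Lemma 3, this proves Theorems A and B. ∎
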